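# Counting perfect codes: an upper bound from the geometry of numbers, and a disproof of the Krotov–Avgustinovich conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are at most $\exp\big(O(n\,2^{\,n-\sqrt{\pi n/2}})\big)$ binary 1-perfect codes of length $n$, with an analogous bound for every alphabet. Earlier bounds saved only a power of $n$ in the trivial exponent $2^n$. We also disprove the conjecture of Krotov and Avgustinovich that their lower bound is asymptotically exact. The upper-bound method further shows that there are only $2^{o(2^n)}$ bent functions in $n$ variables, which disproves Tokareva's bent sum conjecture.

## 1. Known and new results

Let $Q=\{0,\dots,q-1\}$. A set $C\subseteq Q^n$ is a *1-perfect code* if the Hamming balls of radius 1 around its words partition $Q^n$. Let $B_q(n)$ be the number of such codes, and put $B=B_2$. Logarithms are binary unless another base is indicated. The literature below is described from [1] and from memory.

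### Upper bound

The standard upper bound, quoted as the record in [1], is due to Avgustinovich [2]:
$$\log B(n)=O(2^n n^{-3/2}\log n).$$
I know of no earlier bound that saves more than a fixed power of $n$ over $2^n$.

**Theorem 1.** For every integer $q\ge2$ there is a constant $c_q$ such that
$$B_q(n)\le \exp\Big(c_q\,n\,q^{\,n-\sqrt{\pi n/q}}\Big).$$
In particular, for $n=2^r-1$,
$$\log\log B(n)\le n-\sqrt{\pi n/2}+\log n+O(1).$$

### Lower bound

Let $N\ge16$ be a power of two. For powers of two $k\le N/2$, put
$$a_k=\frac{2^{k-1}}k,\qquad s_k=\frac12\binom{N/k}{N/(2k)},\qquad d_k=2s_k^{\,k},$$
and define
$$K(N)=\frac{N!}{6\,((N/4)!)^4}\prod_{k=4,8,\dots,N/2}d_k^{\,a_k}.$$
This is the asymptotic formula of [1, Theorem 1], with the index $k$ replaced by $N/k$. Krotov and Avgustinovich proved $B(N-1)\ge(1-o(1))K(N)$, the best lower bound known to me. Their Conjecture 1 states that $B(N-1)\sim K(N)$.

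**Theorem 2.** We have $B(N-1)\ge(15-o(1))K(N)$. Hence the Krotov–Avgustinovich conjecture is false.

### Further consequences

The *Walsh transform* of $f:\mathbb F_2^n\to\mathbb Z$ is $\hat f(u)=\sum_x f(x)(-1)^{u\cdot x}$. A Boolean function $F$ is *bent* if $f=(-1)^F$ satisfies $|\hat f|=2^{n/2}$ everywhere.

For the number $b_n$ of bent functions, the best bound known to me is Potapov's $\log b_n\le(11/32+o(1))2^n$ [4]. Tokareva [5] conjectured that, for even $n$, every Boolean function of algebraic degree at most $n/2$ is a sum of two bent functions.

**Theorem 3.** The number of functions $f:\mathbb F_2^n\to\{\pm1\}$ whose Walsh coefficients are all divisible by $2^{\lceil n/2\rceil}$ is at most
$$\exp\Big(O\big(n^2\,2^{\,n-\sqrt{n/(2\pi)}}\big)\Big).$$
In particular $\log b_n=o(2^n)$, and Tokareva's conjecture fails for every sufficiently large even $n$.

Let $Q(d,q)$ be the number of $d$-ary quasigroups of order $q$. Potapov and Krotov [6] proved $\log Q(d,q)=O_q((q-2)^d)$ for $q\ge5$.

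**Theorem 4.** For fixed $q\ge2$,
$$\log Q(d,q)=O_q\big(d^2\,q^{\,d(q-2)/(q-1)}\big).$$
The base $q^{(q-2)/(q-1)}$ is smaller than $q-2$ for every $q\ge8$.

### Method

The difference of two perfect codes is a short vector in the lattice of integer eigenfunctions of the Hamming graph. We show that this lattice has a large determinant. Symmetry then forces all its sublattices to have large determinants, and the reverse Minkowski theorem implies that it has few short vectors. That theorem is the only deep external result we use.

## 2. Short vectors in symmetric lattices

For a Euclidean lattice $L$ of rank $D\ge1$, let $\det L$ be its covolume in its real span, and set
$$\Delta(L)=(\det L)^{2/D}.$$
We put $\det\{0\}=1$. The following theorem was conjectured by Dadush.

**Reverse Minkowski theorem** (Regev and Stephens-Davidowitz [3]). *Let $L$ have rank $D$, and suppose that $\det L'\ge1$ for every sublattice $L'\subseteq L$, of any rank. Then*
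$$\sum_{v\in L}e^{-\pi t^2\|v\|^2}\le\frac32,\qquad t=10(\log D+2).$$

Reading the logarithm as binary rather than natural only weakens this statement.

**Lemma 5.** Let $L\subseteq\mathbb Z^X$ be a lattice of rank $D\ge1$. Suppose that a group $G$ of orthogonal maps preserves $L$ and acts irreducibly on its real span. Then, for all $R\ge0$,
$$\ln\big|\{v\in L:\|v\|^2\le R\}\big|\le 1+100\pi(\log D+2)^2\,\frac{R}{\Delta(L)}.$$

*Proof.* The first step is the standard argument behind the Stuhler–Grayson canonical filtration [7].

Let $\delta$ be the minimum of $\Delta(M)$ over nonzero sublattices $M\subseteq L$. It is attained because every $(\det M)^2$ is a positive integer. Put
$$\nu(M)=\delta^{-\operatorname{rank}(M)/2}\det M\ge1.$$
Choose $M$ of maximal rank with $\nu(M)=1$. It is primitive in $L$, since otherwise its saturation would have smaller determinant.

For $g\in G$ we have
$$\det(M+gM)\det(M\cap gM)\le\det M\,\det(gM).$$
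Indeed, after projecting orthogonally to $M\cap gM$, this says that the covolume of a direct sum is at most the product of the covolumes. The ranks on the two sides have equal sums, so
$$\nu(M+gM)\,\nu(M\cap gM)\le1.$$
Hence $\nu(M+gM)=1$. By maximality, $M$ and $gM$ have the same span.

Irreducibility now gives $\operatorname{rank}M=D$. Thus $M=L$ and $\delta=\Delta(L)$.

The reverse Minkowski theorem therefore applies to $\delta^{-1/2}L$. Each $v\in L$ with $\|v\|^2\le R$ contributes at least $e^{-\pi t^2R/\delta}$ to the sum, which proves the bound. ∎

## 3. Determinants of the Hamming eigenlattices

Write $\mathbb R^Q=\mathbb R\mathbf 1\oplus U$, where $U$ is the space of zero-sum vectors. For $S\subseteq[n]$, let $V_S\subseteq\mathbb R^{Q^n}$ be the tensor product with factors $U$ at the positions in $S$ and $\mathbb R\mathbf1$ elsewhere. Put
$$V_j=\bigoplus_{|S|=j}V_S,\qquad L_j=V_j\cap\mathbb Z^{Q^n}.$$
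The space $V_j$ is the eigenspace of the adjacency matrix $A$ of the Hamming graph for the eigenvalue $(q-1)n-qj$. It is rational, so $L_j$ spans it.

The group $S_q\wr S_n$ preserves $L_j$ and acts irreducibly on $V_j$. Indeed, $U$ is a nontrivial absolutely irreducible $S_q$-module. The spaces $V_S$ are therefore pairwise nonisomorphic irreducible $S_q^n$-modules, and $S_n$ permutes those with $|S|=j$ transitively.

So Lemma 5 applies to $L_j$, and we need a lower bound on $\Delta(L_j)$.

**Proposition 6.** Let $\bar m=n-j+j/(q-1)$. Then
$$\log_q\Delta(L_j)\ge\sqrt{\pi\bar m/2}-2 .$$
Moreover, $\log_q\Delta(L_n)\ge n/(q-1)$.

We use three lemmas. The first is a known fact about inclusion matrices (compare Wilson [8]), which we prove for completeness.

**Lemma 7.** Let $0\le k\le\min(i,m-i)$. Over any field, the polynomials of degree at most $k$ in $y_1,\dots,y_m$, restricted to the 0/1 vectors of weight $i$, form a space of dimension $r(m,i,k)\ge\binom mk$.

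*Proof.* We use induction on $m$. The case $k=0$ is trivial.

If $k=m-i$, the products $\prod_{a\notin S}(1-y_a)$ with $|S|=i$ are the indicators of all $\binom mk$ points.

Otherwise $1\le k\le\min(i,m-1-i)$. Restriction to $y_m=0$ has an image of dimension $r(m-1,i,k)$. Its kernel contains all functions $y_m\,p(y_1,\dots,y_{m-1})$ with $\deg p\le k-1$. Therefore
$$r(m,i,k)\ge r(m-1,i,k)+r(m-1,i-1,k-1)\ge\binom mk.\qquad∎$$

Write $x_+=\max(x,0)$. For $0\le h\le m/2$, define
$$\sigma(m,h)=\binom mh^{-1}\sum_{k<h}\binom mk .$$

**Lemma 8.** Let $m=i+\ell$ and $h=\min(i,\ell)$. Let $\Gamma$ be the lattice of integer vectors $(c_S)$, indexed by the $i$-subsets of $[m]$, that satisfy
$$\lambda_T(c):=\sum_{S\supseteq T}c_S\in q^{\,i-|T|}\mathbb Z\qquad\text{whenever }|T|\le i. \tag{1}$$
Its index $I$ in the lattice of all integer vectors satisfies
$$\log_q I\ge\binom mi\big(\sigma(m,h)+(i-\ell)_+\big).$$

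*Proof.* The case $i=0$ is trivial, so let $i\ge1$. Let $p$ be a prime divisor of $q$, and let $p^a$ be the exact power of $p$ dividing $q$.

Choose nested families $\mathcal T_0\subseteq\dots\subseteq\mathcal T_{i-1}$ such that the members of $\mathcal T_k$ have size at most $k$ and index a basis, modulo $p$, of the span of $\{\lambda_T:|T|\le k\}$. The sets added at stage $k$ have size exactly $k$.

The coefficient vector of $\lambda_T$ is the evaluation of $\prod_{b\in T}y_b$ on the vectors of weight $i$. Lemma 7 thus gives
$$|\mathcal T_k|\ge\binom m{\min(k,\ell)}.$$

Integer linear forms that are independent modulo $p$ are jointly surjective modulo every power of $p$. So the chosen forms define a surjection onto
$$\prod_{T\in\mathcal T_{i-1}}\mathbb Z/p^{a(i-|T|)}\mathbb Z ,$$
and this surjection vanishes on $\Gamma$. The exponent of $p$ in $I$ is therefore at least $a$ times
$$\sum_{T\in\mathcal T_{i-1}}(i-|T|)=\sum_{k<i}|\mathcal T_k|\ge\sum_{k<h}\binom mk+(i-\ell)_+\binom mh .$$
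This holds for every prime divisor of $q$, and $\binom mh=\binom mi$. ∎

**Lemma 9.** For $0\le h\le m/2$,
$$g(m,h):=m-2h+2\sigma(m,h)\ge\sqrt{\pi m/2}-1.$$

*Proof.* If $h+1\le m/2$, then
$$\sigma(m,h+1)=\frac{h+1}{m-h}\big(\sigma(m,h)+1\big)\le\sigma(m,h)+1.$$
Hence $g(m,h)$ is nonincreasing in $h$. By the symmetry of binomial coefficients, for either parity of $m$,
$$g(m,\lfloor m/2\rfloor)=2^m\Big/\binom m{\lfloor m/2\rfloor}-1.$$
For $m\ge1$, apply the standard estimate $\binom m{\lfloor m/2\rfloor}\le2^m\sqrt{2/(\pi m)}$. The case $m=0$ is immediate. ∎

*Proof of Proposition 6.* Let $e_0,\dots,e_{q-1}$ be the standard basis of $\mathbb Z^Q$. Put
$$z=e_0-\tfrac1q\mathbf1,\qquad w_a=e_a-e_0\quad(2\le a\le q-1).$$
The vectors $\mathbf1,e_0,w_2,\dots,w_{q-1}$ form a $\mathbb Z$-basis of $\mathbb Z^Q$. Replacing $e_0$ by $z$ preserves the Gram determinant. Since $\mathbf 1\perp U$ and $\|\mathbf1\|^2=q$, the vectors $z,w_2,\dots,w_{q-1}$ form a basis of $U$ with Gram determinant $1/q$.

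**An auxiliary lattice.** Put $\ell=n-j$. Consider the tensors with $\ell$ factors $\mathbf1$ and $j$ factors from $\{z,w_2,\dots,w_{q-1}\}$. They form a basis of $V_j$. Let $\Pi$ be the lattice they generate.

The quantity $\Delta$ is multiplicative under tensor products and unchanged by orthogonal sums of isometric copies. Hence
$$\log_q\Delta(\Pi)=\ell-\frac j{q-1}. \tag{2}$$

**The index of $L_j$.** Group the basis tensors according to the positions and names of their $w$-factors. In a group with $j-i$ such factors, there remain $m=\ell+i$ positions. The members of the group are indexed by the $i$-sets $S$ of positions carrying $z$.

Suppressing the $w$-factors and the factors $\mathbf1$, we have
$$z^{\otimes S}=\sum_{T\subseteq S}(-1/q)^{\,i-|T|}\,e_0^{\otimes T}.$$
This is an expansion in a $\mathbb Z$-basis of $\mathbb Z^{Q^n}$. Different groups use disjoint parts of that basis.

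Consequently, a real combination of our basis tensors is integral exactly when its coefficients satisfy (1) in every group. The conditions with $|T|=i$ say that the coefficients are integers. Thus $L_j\subseteq\Pi$, and $[\Pi:L_j]$ is the product over all groups of the indices in Lemma 8.

**Averaging.** Choose a basis tensor of $\Pi$ uniformly at random. Its number $i$ of $z$-factors is binomial with parameters $j$ and $1/(q-1)$. (For $q=2$, simply $i=j$.) Put $m=\ell+i$ and $h=\min(i,\ell)$.

We have $\Delta(L_j)=\Delta(\Pi)[\Pi:L_j]^{2/\dim V_j}$. By (2) and Lemma 8,
$$\log_q\Delta(L_j)\ge\mathbb E\big[\ell-i+2(i-\ell)_++2\sigma(m,h)\big]=\mathbb E\,g(m,h). \tag{3}$$

If $j=n$, then $h=0$ and $g(m,0)=m=i$. The right side of (3) is then $n/(q-1)$, which proves the second assertion.

The first assertion is trivial if $\bar m<1$, because $\Delta(L_j)\ge1$. Otherwise, note that $\mathbb Em=\bar m$ and $\operatorname{Var}m\le\bar m$. Apply
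$$\sqrt x\ge1+\tfrac12(x-1)-\tfrac12(x-1)^2\qquad(x\ge0)$$
to $x=m/\bar m$. This gives $\mathbb E\sqrt m\ge\sqrt{\bar m}-\tfrac12$. Now (3) and Lemma 9 complete the proof. ∎

## 4. Proofs of the upper bounds

### Proof of Theorem 1

A code $C$ is 1-perfect exactly when $(A+I)1_C=\mathbf1$. We may assume that at least two such codes exist. Fix one of them, $C_0$.

The map $C\mapsto1_C-1_{C_0}$ is injective and takes values in the $(-1)$-eigenspace of $A$. Its image therefore lies in $L_j$ with $j=((q-1)n+1)/q$. Every vector in the image has squared norm at most
$$2|C_0|=\frac{2q^n}{1+(q-1)n}.$$

For this $j$ we have $\bar m\ge(2n-1)/q$. Proposition 6 gives
$$\log_q\Delta(L_j)\ge\sqrt{\pi n/q}-3.$$
Since $\operatorname{rank}L_j\le q^n$, Lemma 5 yields the explicit bound
$$\ln B_q(n)\le1+\frac{200\pi\,(n\log q+2)^2}{1+(q-1)n}\;q^{\,n+3-\sqrt{\pi n/q}}.\qquad∎$$

### Proof of Theorem 3

Put $e=\lceil n/2\rceil$, and consider the full-rank lattice
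$$\Lambda=\{f\in\mathbb Z^{\mathbb F_2^n}:\ \hat f(u)\equiv0\pmod{2^e}\text{ for all }u\}.$$
It is preserved by translations of the argument and by multiplication by the characters $(-1)^{u\cdot x}$. The group generated by these orthogonal maps acts irreducibly: the character multiplications span all diagonal matrices, and the translations permute the coordinates transitively.

The Walsh matrix is the $n$-th tensor power of
$$\begin{pmatrix}1&1\\1&-1\end{pmatrix}=\begin{pmatrix}1&0\\1&-1\end{pmatrix}\begin{pmatrix}1&0\\0&2\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
The outer factors are unimodular. So the Smith form of the Walsh matrix has the entry $2^k$ with multiplicity $\binom nk$, and
$$\log\det\Lambda=\sum_k\binom nk(e-k)_+ .$$
By the formula for the mean absolute deviation of a binomial variable and Stirling's formula,
$$\log\Delta(\Lambda)\ge2^{-n}\sum_k\binom nk\Big|k-\frac n2\Big|=2^{-n}\,e\binom ne=\sqrt{\frac n{2\pi}}+o(1).$$
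Every $\pm1$ vector has squared norm $2^n$. Lemma 5 with $D=R=2^n$ proves the stated bound.

There are at least $2^{2^{n-1}}$ Boolean functions of degree at most $n/2$. There are at most $b_n^2=2^{o(2^n)}$ sums of two bent functions. Tokareva's conjecture therefore fails for all large even $n$. ∎

### Proof of Theorem 4

Put $n=d+1$. The graph of a $d$-ary quasigroup is a subset of $Q^n$ that meets every axis-parallel line exactly once. The difference of the indicators of two such graphs has zero sum on every line, so it lies in $L_n$. Its squared norm is at most $2q^d$.

Proposition 6 gives $\Delta(L_n)\ge q^{n/(q-1)}$, and Lemma 5 gives the bound.

The inequality $q^{(q-2)/(q-1)}<q-2$ is equivalent to
$$(q-1)\ln\frac q{q-2}<\ln q.$$
The left side equals $2\sum_{r\ge0}(q-1)^{-2r}/(2r+1)$, so it decreases with $q$. At $q=8$ the inequality is $(4/3)^7<8$, which is true. ∎

## 5. Proof of Theorem 2

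We first recast the construction of [1] as repeated refinement of tilings. We then show that refinement is almost injective from any starting tiling. Finally, we construct asymptotically fifteen times as many starting tilings as [1] uses.

### 5.1. Cells and tilings

Let $k\le N$ be a power of two. Partition $[N]$ into $k$ blocks of equal size. Prescribe a parity for each block, with even total. The set $X\subseteq\mathbb F_2^N$ of words with these block parities is a *$k$-cell*.

A cell determines its partition: distinct coordinates $a,b$ share a block exactly when $X+e_a+e_b=X$.

The neighbourhood $\Omega(X)$ consists of the words that violate exactly one parity condition. It has size $k2^{N-k}$.

A *$k$-tiling* is a set of $k$-cells whose neighbourhoods partition the odd-weight words. Its cells may use different partitions. It has $a_k=2^{k-1}/k$ cells, at mutual distances at least 4.

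Let $T_k$ be the number of $k$-tilings. The $N$-cells are single even-weight words, so the $N$-tilings are the extended 1-perfect codes. Thus
$$T_N=B(N-1).$$

### 5.2. Refinement

Let $X$ be a $k$-cell with $k\le N/2$. Bisect each block into two equal halves, which can be done in $s_k^k$ ways. This divides $X$ into $2^k$ cells with $2k$ blocks. They are indexed by the vector in $\mathbb F_2^k$ that lists the parities of the first halves, under any fixed ordering of the halves.

Keep either all subcells with even-weight index or all subcells with odd-weight index. Call the resulting set a *family* with *parent* $X$. Each $X$ has exactly $d_k=2s_k^k$ families.

The neighbourhoods of the members of a family partition $\Omega(X)$. Indeed, a word of $\Omega(X)$ has one incorrect block. Correcting it in the first half or in the second half leads to two subcells whose indices differ in one position. Exactly one of these is kept.

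Replacing each cell of a $k$-tiling by one of its families therefore gives a $2k$-tiling, called a *refinement*.

**Lemma 10.** For $8\le k\le N/2$,
$$T_{2k}\ge(1-\varepsilon_k)\,T_k\,d_k^{\,a_k},\qquad\text{where }\ \varepsilon_k=(4k)^k\,d_k^{\,1-2^{k/2-1}}.$$

*Proof.* The members of a family share a partition into $2k$ blocks. The parent defines a perfect matching $M$ on these blocks. The parity vectors of the members form a coset of the space $R_M\subseteq\mathbb F_2^{2k}$ of indicators of unions of an even number of pairs from $M$. So one member together with $M$ determines both the family and its parent.

Fix a $k$-tiling $\mathcal T$. Its $d_k^{a_k}$ refinements are distinct. Let $\mathcal R$ be a uniformly random one, so that the families of the cells are chosen independently. It suffices to show that $\mathcal R$ also refines another $k$-tiling with probability at most $\varepsilon_k$.

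In that event, $\mathcal R$ contains a family whose parent is not in $\mathcal T$. Call such a family a *candidate* if it occurs in at least one refinement of $\mathcal T$. Choosing one member and a matching shows that the number of candidates is at most
$$a_kd_k2^{k-1}(2k-1)!!\le(4k)^kd_k. \tag{4}$$

Fix a candidate $\mathcal F'$, with matching $M'$. Let $X\in\mathcal T$ contain a member $Y$ of $\mathcal F'$. The event $\mathcal F'\subseteq\mathcal R$ forces $X$ to choose its unique family containing $Y$. Let $M$ be the matching of this family. The two parents differ, so $M\ne M'$.

We claim that $M\cap M'=\varnothing$. Otherwise, choose pairs $p\in M\cap M'$ and $p'\in M'\setminus M$. Flipping the parities of $Y$ on $p\cup p'$ gives another member $Y'$ of $\mathcal F'$. Every word of $Y'$ violates exactly two parity conditions of $X$, so it has distance exactly 2 from $X$. But it also lies in a cell of $\mathcal T$, which is impossible. This proves the claim.

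It follows that $M\cup M'$ consists of at most $k/2$ cycles. A vector in $R_M\cap R_{M'}$ is constant on each cycle. Hence $X$ contains at most $2^{k/2}$ of the $2^{k-1}$ members of $\mathcal F'$.

The event $\mathcal F'\subseteq\mathcal R$ therefore forces the choices of at least $2^{k/2-1}$ cells. Its probability is at most $d_k^{-2^{k/2-1}}$. A union bound using (4) finishes the proof. ∎

For each fixed $k\ge8$, we have $d_k\to\infty$ as $N\to\infty$, so $\varepsilon_k\to0$. Also $d_k\ge2$, and
$$\sum_{k=8,16,\dots}(4k)^k\,2^{\,1-2^{k/2-1}}<\infty.$$
By dominated convergence, $\sum_{k=8,16,\dots,N/2}\varepsilon_k\to0$. Iterating Lemma 10 gives
$$B(N-1)\ge(1-o(1))\,T_8\prod_{k=8,16,\dots,N/2}d_k^{\,a_k}. \tag{5}$$

### 5.3. New 8-tilings

The next construction partitions the even and odd words of a block independently, in the spirit of Phelps's product construction [9]. Put
$$P=\frac{N!}{24\,((N/4)!)^4},\qquad s=s_4.$$
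Make the following choices.

1. Partition $[N]$ into four equal blocks $E_1,\dots,E_4$, ordered by their least elements. There are $P$ choices.
2. For each $i$, choose two different bisections $\beta_i^0,\beta_i^1$ of $E_i$. There are $(s(s-1))^4$ choices. In each bisection, the first half is the one containing $\min E_i$.
3. Choose an even-weight coset $H\subseteq\mathbb F_2^8$ of an extended Hamming code. There are $8!/|AGL(3,2)|=30$ such linear codes, each with 8 even-weight cosets. This gives 240 choices.

For $x\in\mathbb F_2^{E_i}$ of parity $\epsilon$, let $\varphi_i(x)\in\mathbb F_2^2$ list the parities of $x$ on the two halves of $\beta_i^\epsilon$. Define
$$\varphi=(\varphi_1,\dots,\varphi_4):\mathbb F_2^N\to\mathbb F_2^8.$$

**The sets $\varphi^{-1}(\mu)$, $\mu\in H$, form an 8-tiling.** Write $\mu=(u_1,v_1,\dots,u_4,v_4)$. Its preimage is the 8-cell that prescribes the parities $u_i,v_i$ on the halves of $\beta_i^{u_i+v_i}$.

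Each $\varphi_i$ preserves parity, and any two words of $\mathbb F_2^2$ with opposite parities are adjacent. Hence $\varphi$ maps adjacent words to adjacent words and cannot increase distances.

The sixteen cells thus have mutual distances at least 4, so their neighbourhoods are disjoint. Together these neighbourhoods contain $16\cdot8\cdot2^{N-8}=2^{N-1}$ words, which are all the odd-weight words.

**Different choices give different tilings.** The extended Hamming code has dual distance 4. So each sum $u_i+v_i$ takes both values on $H$, and both bisections of $E_i$ occur among the cells.

Two different bisections of $E_i$ have only the trivial common coarsening. Therefore $\{E_1,\dots,E_4\}$ is recovered as the finest common coarsening of the partitions of all the cells.

The bisection $\beta_i^\epsilon$ is then recovered from any cell with parity $\epsilon$ on $E_i$. This determines $\varphi$, and $H$ is the image under $\varphi$ of the union of the cells.

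We conclude that
$$T_8\ge240\,P\,(s(s-1))^4.$$
On the other hand, since $a_4=2$ and $d_4=2s^4$,
$$K(N)=16\,P\,s^8\prod_{k=8,16,\dots,N/2}d_k^{\,a_k}.$$
Since $s\to\infty$, inequality (5) gives
$$\frac{B(N-1)}{K(N)}\ge(1-o(1))\,\frac{240}{16}\Big(1-\frac1s\Big)^4=15-o(1).\qquad∎$$

## 6. What remains open

For $n=2^r-1$, we now have
$$\frac n2-\log n-O(1)\le\log\log B(n)\le n-\sqrt{\pi n/2}+\log n+O(1).$$
These results do not determine the leading term of $\log\log B(n)$, and they do not decide whether $B(N-1)/K(N)$ is bounded. The improvements are asymptotic: the upper bounds are not useful at small lengths.
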